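\documentclass[12pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newcommand{\uq}{\mathbf U}
\newcommand{\uqb}{\mathbf B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
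\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\rank}{rank}

\title{The discrete series of quantized real simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A construction of De Commer attaches to each quantum symmetric pair a
quantization $G_q$ of a real simple Lie group. We determine the discrete series
of $G_q$, in all types and for all $0<q<1$. It is non-empty exactly when
Harish-Chandra's rank condition holds. In that case it is parametrized by the
discrete series of the classical group together with those of the centralizers
of finitely many involutions. We construct the representations and compute
their $K$-types and formal degrees. Equivalently, we find the atomic part of
the Haar integral on the spherical functions of every $K$-type.
\end{abstract}

\section{Introduction and overview}
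Gail Letzter proved that the zonal spherical functions of a quantum symmetric
pair with reduced restricted root system are Macdonald polynomials
\cite{Let04}. Meereboer extended this to spherical functions of type $\chi$ by
computing the Haar integral on them \cite{Mee25}. Further scalar cases are due
to Schl\"osser \cite{Sch26} and Han \cite{Han26}, and matrix-valued cases to
Meereboer and Schl\"osser \cite{MS25}.

In the classical theory such functions serve to decompose the regular
representation of a real semisimple group $G_\R$, one $K$-type at a time. The
building blocks of that decomposition are the discrete series of Harish-Chandra
\cite{HC66}. De Commer \cite{DC24} has used quantum symmetric pairs to define a
quantization $G_q$ of $G_\R$. Its regular representation is controlled by the
Haar integral on spherical functions, and one can ask for its discrete series.
The group $SL(2,\R)$ has been studied by De Commer and Dzokou Talla
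\cite{DCDT1,DCDT2}, and the Plancherel formula for complex groups is due to
Voigt and Yuncken \cite{VY23}. We know of no determination of the discrete
series for the other non-compact real forms.

This paper answers the question for every real form of a simple Lie algebra.
Let $K\subset G_\R$ be a maximal compact subgroup. If $\rank K<\rank G_\R$, then
$G_q$ has no discrete series (Theorem \ref{thm:outer}). Otherwise the Cartan
involution is conjugation by an element $\theta$ of a maximal torus of $K$. Let
$s$ run over the elements $\theta\,w(\theta)^{-1}$, with $w$ in the Weyl group,
and let $G^s_\R$ be the connected centralizer of $s$. Theorem \ref{thm:main}
states the following.
\begin{enumerate}[(i)]
\item Each discrete series representation $\pi^{\mathrm{cl}}_{s,\Lambda}$ of
$G^s_\R$, with Harish-Chandra parameter $\Lambda$, gives a discrete series
representation $\pi_{s,\Lambda}$ of $G_q$. These exhaust the discrete series,
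and two of them are equivalent only if their parameters are $K$-conjugate.
\item The $K$-types of $\pi_{s,\Lambda}$ are obtained by inducing those of
$\pi^{\mathrm{cl}}_{s,\Lambda}$ from $K\cap G_\R^s$ to $K$.
\item The formal degree of $\pi_{s,\Lambda}$ is an explicit constant times
$\prod_{\alpha>0}|q^{-(\Lambda,\alpha)}-s^\alpha q^{(\Lambda,\alpha)}|$.
\end{enumerate}
For $s=1$ these are $q$-analogs of Harish-Chandra's theorem and of Blattner's
formula. The families with $s\neq1$ have no counterpart for $G_\R$. For
$SL(2,\R)$ they reduce to the doubling that is visible in \cite{DCDT1}. We also
determine the whole spectral measure of the center on every $K$-type, through
its moments. We do not decompose the continuous spectrum into irreducible
representations.

No radial parts are computed. The representations are realized on highest
weight vectors in a tensor product of two highest weight modules. They are
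linked to the Haar integral by a trace formula. For finite dimensional modules
this is a variant of Verlinde's formula, and it extends by Zariski density. The
strategy of reading off the discrete series from a generating function for the
trace is modeled on Opdam's work on affine Hecke algebras \cite{Opd04}. The
passage to highest weight modules in Section \ref{sec:const} is related to the
work of De Commer and Matassa \cite{DCM20} and of Mudrov \cite{Mud22}. For
formal $q$, the eigenvalues of the $K$-matrix are found in \cite{DCNTY23}.

The sections are arranged as follows.

Section \ref{sec:QG} fixes notation and states the results that we quote.
Section \ref{sec:real} recalls $G_q$, relates its regular representation to
spherical functions, and constructs central elements from the universal
$K$-matrix.

Section \ref{sec:spec} expresses the point masses of the spectral measure of
the center through its moments. This settles the case of unequal rank.

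Section \ref{sec:const} constructs the modules $\pi_{s,\Lambda}$, and Section
\ref{sec:iden} identifies them with the discrete series. Section \ref{sec:apl}
contains consequences for spherical functions, and examples.

\section{Quantum groups and quantum symmetric pairs}\label{sec:QG}
Let $G$ be a simply connected complex simple group, with roots
$\cR\supset\cR^+$, weight lattice $P$, Weyl group $W$, Weyl vector $\rho$ and
maximal torus $T=\Hom(P,\C^\times)$. The value of $t\in T$ on $\xi\in P$ is
written $t^\xi$. Fix $0<q<1$ and put
\[p=q^{-2}>1.\]
For $x\in P\otimes\R$ let $p^x\in T$ be the element $\xi\mapsto p^{(x,\xi)}$.
Define $\log t\in P\otimes \R$ by $|t|=p^{\log t}$. In $\C[P]$ we set
\[\Alt=\sum_{w\in W}\sgn(w)w,\qquad \delta=\Alt e^\rho,\qquad
m_\xi=\sum_{w\in W}e^{w\xi}.\]
We call $t$ \emph{regular} if $\delta(t)\ne0$. Since $G$ is simply connected,
the stabilizer $W_t$ is generated by the reflections $s_\alpha$ with
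$t^\alpha=1$, and $s_\alpha t=t$ implies $t^\alpha=1$.

Let $\uq$ be the quantum group with generators $E_i,F_i$ and $K_\nu$
$(\nu\in P)$, with the coproduct $\triangle$ of \cite{Mee25} and the compact
$*$-structure. Let $\cC$ be the category of finite dimensional unitary modules
of type 1. Its simple objects are the $L(\lambda)$, with characters
$\ch_\lambda$ and quantum dimensions $\delta(p^{\lambda+\rho})/\delta(p^\rho)$.

We use the braiding $c$ for which $Q_{N,E}:=c_{E,N}c_{N,E}$ acts by
$p^{(\lambda,\mu)}$ on a product of highest weight vectors of weights
$\lambda,\mu$. It is defined for $E\in\cC$ and any weight module $N$, and
$c_{E,F}^*=c_{F,E}$ in $\cC$. We write $\tr_E$ for the partial quantum trace
over a last tensor factor $E$, and $\Tr$ for the ordinary trace. If $b$ is
$c_{E,F}$ or $c_{F,E}^{-1}$, then any linear endomorphism $Y$ of a space
$X\otimes E$ satisfies
\begin{equation}\label{eq:slide}
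\tr_E\big((1\otimes b)(Y\otimes1_F)(1\otimes b^{-1})\big)=\tr_E(Y)\otimes1_F .
\end{equation}

\subsection{Highest weight modules}
For a weight module $N$ and $t\in T$, let $N[t]$ be the subspace on which each
$K_{-2\nu}$ acts by $t^\nu$. For $z\in T$ let $M(z)$ be a Verma module with
highest weight vector in $M(z)[zp^{-\rho}]$, and let $N(z)$ be its simple
quotient. Thus $L(\lambda)=N(p^{\lambda+\rho})$. These modules are determined up
to tensoring with a one-dimensional module $S$ on which the $K_\nu$ act by
signs. Nothing below depends on this choice, because $Q_{S\otimes N,E}=Q_{N,E}$.

The central element $\tr_EQ_{-,E}$ acts on $M(z)$ by $\ch_E(z)$. This identifies
the center of $\uq$ with $\C[P]^W$. We call $z$ \emph{maximal} if $Wz$ contains
no $zp^\beta$ with $\beta$ a non-empty sum of positive roots. This holds if
$\log z$ is dominant. For maximal $z$ the module $M(z)$ is projective in
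category $\mathcal O$, by the decomposition according to central characters.

For $E,F\in\cC$ let $\cH(E,F)$ be the space of elements of
$\uq\otimes\Hom(E,F)$ that intertwine the diagonal actions of $\uq$. They give
$\uq$-linear maps $N\otimes E\to N\otimes F$ for all $N$. The next theorem
collects the description of the locally finite part of $\uq$, the Verma module
annihilator theorem, and Verma's theorem. See \cite{JL95}, and \cite{VY20} for
real $q$.

\begin{thm}\label{thm:JL}
\begin{enumerate}[(i)]
\item The map $j\mapsto(1\otimes j)(Q_{-,L}\otimes1)(1\otimes\mathrm{coev}_L\otimes1_E)$
is an isomorphism from
$\bigoplus_{L\text{ simple}}\Hom_\uq(L\otimes L^*\otimes E,F)$ onto $\cH(E,F)$.
\item Every $\uq$-linear map $M(z)\to M(z)\otimes E$ is given by an element of
$\cH(\C,E)$.
\item If $\alpha\in\cR^+$ and $z^\alpha=p^{n(\alpha,\alpha)/2}$ for an integer
$n>0$, then $M(s_\alpha z)\subset M(z)$.
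\end{enumerate}
\end{thm}

\subsection{Quantum symmetric pairs}
Let $G_\R$ be a non-compact real form of $G$, with maximal compact subgroup $K$
and Satake diagram $(\mathbf I_\bullet,\tau)$. Let $w_0$ and $w_\bullet$ be the
longest elements of $W$ and of the Weyl group of $\mathbf I_\bullet$. The
diagram automorphism $\sigma=-w_0\tau$ is trivial exactly when
$\rank K=\rank G$.

Let $\uqb\subset\uq$ be the right coideal subalgebra of Letzter and Kolb with
the standard $*$-invariant parameters, cf. \cite{DCNTY19,DCM20}. Thus
$\boldsymbol s=0$, $c_{\tau(i)}=\pm c_i$ and $\uqb^*=\sigma(\uqb)=\uqb$. Let
$\cM$ be the category of $\uqb$-submodules of objects of $\cC$. It is semisimple
and stable under $V\mapsto V\otimes E$. Its simple objects are called
\emph{$K$-types}, and $\epsilon$ denotes the trivial one.

\begin{thm}\label{thm:QSP}
\begin{enumerate}[(i)]
\item \cite{Let00,DCM20} The dimension of $L(\lambda)^\uqb$ equals the dimension
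of the $K$-invariants in the classical module. In particular it is at most one,
and it vanishes unless $\sigma\lambda=-w_0\lambda$.
\item \cite{BK19,Kol20,DCNTY19} There are $\uqb$-linear isomorphisms
$\cK_{V,E}:V\otimes E^\sigma\to V\otimes E$, natural in $V\in\cM$ and
$E\in\cC$, with
\begin{align}
\cK_{V\otimes L,E}&=(1\otimes c_{E,L})(\cK_{V,E}\otimes1)(1\otimes c_{L,E^\sigma}),
\label{eq:K1}\\
\cK_{V,E\otimes F}&=(\cK_{V,E}\otimes1)(1\otimes c_{F,E^\sigma})
(\cK_{V,F}\otimes1)(1\otimes c^{-1}_{F^\sigma,E^\sigma}).\label{eq:K2}
\end{align}
On the underlying space of $E$ we have $\cK_E:=\cK_{\epsilon,E}=\mathfrak XD$.
Here $D$ maps each weight $\mu$ to $w_\bullet w_0\mu$, and $\mathfrak X-1$ is a
sum of elements of $\uq^+$ whose weights are not supported on
$\mathbf I_\bullet$.
\end{enumerate}
\end{thm}

Our $K$-matrix differs from the cited one by the ribbon element, so that $Q$
satisfies \eqref{eq:K1} and \eqref{eq:K2} with $\sigma=1$.

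By (i) the algebras $\End_\uqb(E)$ form a continuous family of $C^*$-algebras of
constant dimension over $0<q\le1$. Hence \emph{the $K$-types correspond to the
irreducible representations of $K$, with the same multiplicities in all
$V\otimes E$}.

\begin{lem}\label{lem:star}
For $E=L(\lambda)$, every $\uqb$-linear map $E^\sigma\to E$ that sends the
lowest weight line of $E$ into the line of weight $w_\bullet\lambda$ is a
multiple of $\cK_E$. Moreover $\cK_{V,E}^*=\zeta_E\cK_{V,E^\sigma}$, with a
scalar $\zeta_E$ independent of $V$.
\end{lem}
\begin{proof}
Let $v$ be a lowest weight vector. The operator $\mathfrak X$ fixes the line of
weight $w_\bullet\lambda$, so $\cK_Ev$ spans that line. The $\uqb$-module
generated by this line contains the highest weight vector. It is therefore all
of $E$, because each generator $B_i$ is $F_i$ plus a raising operator. So $v$ is
cyclic, and the first claim follows. As $\mathfrak X^*v=v$, the vector
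$\cK_E^*v$ has weight $w_\bullet\lambda$ too. Hence $\cK_E^*$ is a multiple of
$\cK_{E^\sigma}$. Now use \eqref{eq:K1}.
\end{proof}

\begin{lem}\label{lem:trace}
For $\uqb$-linear $f:E\to F$ and $g:F\to E$ we have $\tr_F(fg)=\tr_E(gf)$.
\end{lem}
\begin{proof}
By duality we may assume that $f=j(u\otimes1_E)$ and $g=(u'^*\otimes1_E)j'$.
Here $j,j'$ are $\uq$-linear, and $u,u'$ are $\uqb$-invariant unit vectors in
simple modules $L,L'$. The map $\tr_E(j'j):L\to L'$ is zero or a scalar. It
follows that $\tr_F(fg)=\kappa_L\tr_E(gf)$, where $\kappa_L=\tr_L(uu^*)>0$.
Taking $f=u^*$ and $g=u$ gives $\kappa_{L^*}\kappa_L=1$. Since $\sigma$
preserves $\uqb$ and $L^\sigma\cong L^*$, we get $\kappa_L=1$.
\end{proof}

So the quantum trace extends to a positive trace $\tr_V$ on $\cM$, with
$\tr_{V\otimes E}=\tr_V\circ\tr_E$. We put $d_V=\tr_V(1)>0$.

\section{Quantized real groups and spherical functions}\label{sec:real}
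\begin{defi}[$G_q$-module]
A \emph{$G_q$-module} is a direct sum $\pi$ of objects of $\cM$, together with
$\uqb$-linear maps $\pi(g):\pi\otimes E\to\pi\otimes F$ that depend linearly on
$g\in\Hom_\uqb(E,F)$ and satisfy
\[\pi(gg')=\pi(g)\pi(g'),\qquad \pi(g\otimes1)=\pi(g)\otimes1,\qquad
\pi(g)=1\otimes g\ \text{ for $\uq$-linear $g$}.\]
It is \emph{unitary} if it has a $\uqb$-invariant inner product with
$\pi(g^*)=\pi(g)^*$. We write $\pi_V=\Hom_\uqb(V,\pi)$.
\end{defi}

Let $A$ be the quantum symmetric space, that is, the span of the matrix
coefficients $c_{\psi,l}$ with $\psi\in\Hom_\uqb(L,\C)$ and $l\in L$. The rule
$x\cdot c_{\psi,l}=\pi(\psi)(x\otimes l)$ identifies $G_q$-modules with
$\uqb$-equivariant $A$-modules. Up to interchanging left and right, these are
the modules over the Drinfeld double coideal of \cite{DCDT2,DC24}. The Haar
integral makes $V\otimes A$ unitary, and we denote its completion by $\Ind V$.
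The regular representation of $G_q$ is $\bigoplus_V(\Ind V)^{\oplus\dim V}$.

\begin{defi}[Discrete series]
The \emph{discrete series} of $G_q$ is the set of equivalence classes of
irreducible closed subrepresentations of the $\Ind V$.
\end{defi}

\subsection{The algebras of spherical functions}
The modules $V\otimes A$ are projective generators. So $G_q$-modules are the
same as contravariant linear functors $V\mapsto\pi_V$ on the category $H$ with
morphisms
\[H(V,V')=\Hom_\uqb(V,V'\otimes A)
=\bigoplus_{L\text{ simple}}\Hom_\uqb(V,V'\otimes L)\otimes\Hom_\uqb(L,\C).\]
For a $K$-type $V$, the algebra $H_V=H(V,V)$ consists of $\End(V)$-valued
spherical functions. The \emph{Haar integral} $h:H_V\to\C$ is the projection
onto the summand $L=\C$. The space $(\Ind V)_V$ is the GNS space of $(H_V,h)$.
We denote its cyclic unit vector by $x_0$.

Let $f:V\otimes E\to V\otimes F$ and $g:F\to E$ be $\uqb$-linear. By duality
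they define an element $[f,g]\in H_V$, with $L=F\otimes E^*$. It acts on
$x\in\pi_V$ by
\[x\cdot[f,g]=\tr_E\big(\pi(g)(x\otimes1)f\big).\]
For unitary $\pi$ the inner product on $\pi_V$ is $\tr_V(x'^*x)$, so Lemma
\ref{lem:trace} gives $[f,g]^*=[f^*,g^*]$. For simple $E,F$ we have
\begin{equation}\label{eq:haar}
h([f,g])=0\quad\text{if }E\not\cong F,\qquad\qquad
h([f,g])=\frac{\tr_E(f)\tr_E(g)}{\dim_qE}\quad\text{if }E=F.
\end{equation}

\begin{lem}\label{lem:center}
The elements $C_E=[\cK_{V,E},\cK_E^{-1}]$ are central in $H_V$. They satisfy
$C_{E\otimes F}=C_EC_F$ and $C_E^*=C_{E^\sigma}$.
\end{lem}
\begin{proof}
On any module $\pi$ the element $C_E$ acts as $\tr_{E^\sigma}Z$, where
$Z=\pi(\cK_E)^{-1}\cK_{\pi,E}$. By \eqref{eq:K1},
\[\pi(\cK_{L,E})^{-1}\cK_{\pi\otimes L,E}
=(1\otimes c_{L,E^\sigma}^{-1})(Z\otimes1)(1\otimes c_{L,E^\sigma}).\]
By naturality of $\cK$ the left sides are intertwined by all $\pi(g)\otimes1$.
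By \eqref{eq:slide} the partial trace of the right side is $C_E\otimes1_L$. So
$C_E$ is an endomorphism of every $\pi$, and is central. Substituting
\eqref{eq:K2} in $C_{E\otimes F}$ and taking the trace over $E^\sigma$ first
gives
\[C_{E\otimes F}=\tr_{F^\sigma}\big(\pi(\cK_F)^{-1}(C_E\otimes1)\cK_{\pi,F}\big)
=C_EC_F.\]
The last claim follows from Lemma \ref{lem:star}.
\end{proof}

We map $\C[P]^W$ to $H_V$ by $\ch_E\mapsto C_E$ and omit this map from the
notation. The $C_E$ are commuting bounded normal operators on $(\Ind V)_V$. Let
$1_\Omega$, for $\Omega\subset T/W$, be their joint spectral projections, and
put
\[\nu_a(\Omega)=\langle1_\Omega\,x_0a,x_0\rangle,\qquad\nu=\nu_1,
\qquad a\in H_V.\]
Then $h(ag)=\int g\,d\nu_a$ for $g\in\C[P]^W$, and $\nu_a$ is absolutely
continuous with respect to the probability measure $\nu$.

\begin{lem}\label{lem:red}
Suppose that we are given pairwise non-isomorphic simple $G_q$-modules with
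finite multiplicities, divided into finite and possibly empty sets $\Pi_z$,
$z\in T/W$. Suppose that there are numbers $d(\pi)\ne0$ with
\begin{equation}\label{eq:fd}
d_V\,\nu_a(\{z\})=\sum_{\pi\in\Pi_z}d(\pi)\Tr(a\,|\,\pi_V)
\end{equation}
for all $K$-types $V$, all $a\in H_V$ and all $z$. Then these modules are
unitary, and their completions form the discrete series.
\end{lem}
\begin{proof}
Let $\pi\subset\Ind V$ be closed and irreducible. The projection of $x_0$ to
$\pi_V$ is non-zero. A closed $H_V$-submodule of $\pi_V$ is the multiplicity
space of the subrepresentation it generates, so $\pi_V$ is irreducible. By
Schur's lemma $\pi_V$ lies in the range of some $1_{\{z\}}$.

This range is the GNS space of the functional \eqref{eq:fd}, which is
$\bigoplus_{\pi'\in\Pi_z}\End(\pi'_V)$. Any simple $H_V$-submodule of it
generates a unitary $G_q$-module. That module is simple, because a proper
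submodule does not contain $V$ and so is orthogonal to the generators. A simple
module is determined by any one of its non-zero multiplicity spaces. So we
obtain exactly the $\pi'\in\Pi_z$ with $\pi'_V\neq0$. Their closures are
irreducible, since the multiplicities are finite.
\end{proof}

We call $z$ the \emph{infinitesimal character} and $d(\pi)$ the \emph{formal
degree} of $\pi\in\Pi_z$.

\section{The spectrum of the center}\label{sec:spec}
Fix a $K$-type $V$. Let $P^\sigma$ and $W^\sigma$ be the fixed points of
$\sigma$. An \emph{exponential polynomial} is a finite sum of functions
$r(\xi)t^\xi$, with $r$ a polynomial and $t\in T$.

\begin{lem}\label{lem:mom}
There is a $W^\sigma$-invariant exponential polynomial $R$ on $P^\sigma$ with
\[\int\ch_\lambda d\nu=
\begin{cases}R(\lambda+\rho)/\delta(p^{\lambda+\rho})&\text{if }\sigma\lambda=\lambda,\\
0&\text{otherwise.}\end{cases}\]
If $\sigma=1$, there is $z_V\in T/W$ with $\tr_E\cK_{V,E}=\ch_E(z_V)$ for all $E$.
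\end{lem}
\begin{proof}
The vanishing follows from \eqref{eq:haar}. For an isomorphism
$j:E\to E^\sigma$ put
\[k(E,j)=\tr_E\big(\cK_{V,E}(1\otimes j)\big),\qquad
k'(E,j)=\tr_E(j^{-1}\cK_E^{-1}).\]
For simple $E$ the integral of $\ch_E$ is $kk'/\dim_qE$. We may take $j$
involutive. Both $k$ and $k'$ are additive, odd in $j$, and multiplicative by
\eqref{eq:K2} and \eqref{eq:slide}. So they are homomorphisms on the ring of
twining characters $t\mapsto\Tr(tj\,|\,E)$.

By Jantzen's formula \cite{Jan73} this ring is $\C[P^\sigma]^{W^\sigma}$, and
the twining character of $L(\lambda)$ is the quotient of the alternating sums
of $e^{\lambda+\rho}$ and of $e^\rho$ over the Coxeter group $W^\sigma$. Hence
$k$ and $k'$ are evaluations at points of $T$. As functions of $\lambda+\rho$
they are alternating exponential polynomials, so their product is invariant.
\end{proof}

The next proof uses a partial fraction decomposition that is familiar from the
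theory of vector partition functions \cite{SV03}.

\begin{lem}\label{lem:supp}
Let $z_0\in T$ with $\log z_0$ dominant. There are $f\in\C[P]^W$ with
$f(z_0)=1$, and a non-empty open cone $\Gamma$ in the dominant chamber, such that
\[|t^{w\xi}|\le|z_0^\xi|\qquad\text{for all }w\in W,\ \xi\in\Gamma\cap P
\text{ and all }t\in\operatorname{supp}\nu\text{ with }f(t)\ne0.\]
\end{lem}
\begin{proof}
Write $g_\xi$ for the coefficients of $g\in\C[P]$. For invariant $g$, Weyl's
character formula and Lemma \ref{lem:mom} give
\[\int g\,d\nu=\frac1{|W^\sigma|}\sum_{\xi\in P^\sigma,\ \delta(p^\xi)\neq0}
(g\delta)_\xi\,\frac{R(\xi)}{\delta(p^\xi)}.\]
The last quotient is a finite sum of terms
$r(\xi)t^\xi\prod_{\alpha\in\Psi}(1-p^{(\alpha,\xi)})^{-1}$ with
$\Psi\subset\cR^+$. For such a term put $\mathfrak a=\R\Psi+(P^\sigma)^\perp$,
and let $x'$ be the orthogonal projection of $\log t$ to $\mathfrak a$. Replacing
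$t$ by $tp^{\pm\alpha}$, with $\alpha\in\Psi$, changes the term by one with
smaller $\Psi$. By induction on $|\Psi|$ we may therefore assume that every term
has $x'\in\sum_{\alpha\in\Psi}[0,1]\alpha+(P^\sigma)^\perp$. Then
\[\phi(\xi)=p^{(x',\xi)}\prod_{\alpha\in\Psi}(1-p^{(\alpha,\xi)})^{-1}\]
is bounded on its domain in $P^\sigma$. Extended by zero to $P$, it depends only
on the restriction of $\xi$ to $\mathfrak a$. Since $(g\delta)_\xi=0$ on the
walls, we obtain a finite sum
\begin{equation}\label{eq:temp}
\int g\,d\nu=\sum_j\sum_{\xi\in P}(g\delta)_\xi\,r_j(\xi)\,t_j^\xi\,\phi_j(\xi),
\qquad x_j:=\log t_j\perp\mathfrak a_j .
\end{equation}

The $j$-th summand vanishes if $g$ vanishes to sufficiently high order on the
coset $t_j\exp(\mathfrak a_j\otimes\C)$. Choose an invariant $f$ with
$f(z_0)=1$ that vanishes to this order on all the cosets that miss $Wz_0$. Let
$J$ index the other cosets, and put $y=\log z_0$. For $j\in J$ the vector $x_j$
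is an orthogonal projection of an element of $Wy$. So $x_j\in Wy$ or
$|x_j|<|y|$. Hence, for dominant $\xi$ with direction close to $y$ (and for all
dominant $\xi$ if $y=0$),
\begin{equation}\label{eq:cone}
(w\xi,x_j)\le(\xi,y)\qquad\text{for all }w\in W,\ j\in J.
\end{equation}
Let $\Gamma$ be an open cone of such $\xi$.

The norms $\|g\|_j=\sum_\xi|g_\xi|p^{(\xi,x_j)}$ are submultiplicative. By Lemma
\ref{lem:center} the complex conjugate of an invariant $g$ agrees on
$\operatorname{supp}\nu$ with $\sum\overline{g_\xi}e^{\sigma\xi}$. This
polynomial has the same norms as $g$, because $\sigma x_j=x_j$. So
\eqref{eq:temp} gives
\[\int|f|^2|g|^{2n}d\nu\le Cn^d\max_{j\in J}\|g\|_j^{2n},\]
with $C$ and $d$ independent of $n$. As $\nu$ is positive, it follows that
$|g(t)|\le\max_{j\in J}\|g\|_j$ for $t\in\operatorname{supp}\nu$ with
$f(t)\ne0$. Take $g=m_{k\xi}$. Since
$\limsup_k|m_{k\xi}(t)|^{1/k}=\max_w|t^{w\xi}|$, the claim follows from
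\eqref{eq:cone}.
\end{proof}

\begin{prop}\label{prop:wiener}
Let $z_0,f,\Gamma$ be as in Lemma \ref{lem:supp}, and let $\xi_1\in\Gamma\cap P$.
Let $\Xi_n$ be the set of $n\xi_1+\sum_ik_i\omega_i$ with integers
$0\le k_i\le\sqrt n$, where the $\omega_i$ are the fundamental weights. Then
\[|W_{z_0}|\,\nu_a(\{z_0\})=\lim_{n\to\infty}\frac1{|\Xi_n|}\sum_{\xi\in\Xi_n}
z_0^{-\xi}\,h(afm_\xi),\qquad a\in H_V.\]
\end{prop}
\begin{proof}
The summand is $\int f(t)\sum_w(wt/z_0)^\xi\,d\nu_a(t)$. For large $n$ we have
$\Xi_n\subset\Gamma$, so the integrands are uniformly bounded. Let $t'=wt/z_0$
with $t\in\operatorname{supp}\nu$ and $f(t)\ne0$. If $|t'|\ne1$, then
$|t'^{\xi_1}|<1$ because $\Gamma$ is open, and the average of $t'^\xi$ tends to
$0$. If $|t'|=1$, the average tends to $0$ unless $t'=1$. Now apply dominated
convergence.
\end{proof}

\begin{thm}\label{thm:outer}
If $\rank K<\rank G$, then $G_q$ has no discrete series.
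\end{thm}
\begin{proof}
We have $\sigma\ne1$, so we can choose $\xi_1$ with $\sigma\xi_1\ne\xi_1$. For
$\xi\in\Xi_n$ the polynomial $fm_\xi$ is a combination of characters
$\ch_\lambda$ with $\lambda=n\xi_1+O(\sqrt n)$. For large $n$ none of these
$\lambda$ is fixed by $\sigma$, so $h(fm_\xi)=0$. By Proposition
\ref{prop:wiener}, $\nu$ has no atoms. Apply Lemma \ref{lem:red} with all
$\Pi_z$ empty.
\end{proof}

\section{Constructing representations}\label{sec:const}
From now on $\rank K=\rank G$, so $\sigma=1$. We identify a maximal torus of $K$
with the compact form of $T$. Then $\cR=\cR_c\sqcup\cR_n$ splits into compact
and non-compact roots. Let $W_K$ and $\rho_c$ be the Weyl group and Weyl vector
of $\cR_c^+=\cR_c\cap\cR^+$. We write $V_\mu$ for the $K$-type of highest weight
$\mu$.

Composites and tensor products of the elements in Theorem \ref{thm:JL}(i) are
computed from naturality, \eqref{eq:K1} and \eqref{eq:K2} alone, cf.
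\cite{BZBJ18}. So replacing $Q_{-,L}$ by $\cK_{V,L}$ defines maps
\[\iota_V:\cH(E,F)\to\Hom_\uqb(V\otimes E,V\otimes F)\]
that respect composition and tensoring with objects of $\cC$. For a $K$-type
$V$, the restriction of $\iota_V$ to the center $\cH(\C,\C)$ is evaluation at
$z_V$.

\subsection{$K$-types as highest weight modules}
\begin{prop}\label{prop:zV}
There is $\theta\in T$, with $\theta^\alpha=1$ on $\cR_c$ and $\theta^\alpha=-1$
on $\cR_n$, such that $V=V_\mu$ satisfies
\[z_V=\theta p^{\mu+\rho_c},\qquad d_V=\delta(z_V)/\delta(z_\epsilon).\]
\end{prop}
\begin{proof}
Let $\mathcal D$ be the space of finitely supported distributions on $T$. It is
a torsion-free $\C[P]$-module, where $e^\mu$ acts as translation by $p^\mu$.
Define $\eta_V\in\mathcal D$ by $\eta_V(g)=d_V\cdot(\Alt g/\delta)(z_V)$, and
extend additively in $V$. For a $K$-type $V$,
\[\sum_{V'}[V\otimes L:V']\,d_{V'}\ch_E(z_{V'})
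=d_V\tr_{L\otimes E}\cK_{V\otimes L,E}.\]
The last trace is $\iota_V$ of a central element. Evaluation on the modules
$L(\lambda)$ shows that this element is
$z\mapsto\delta(z)^{-1}\sum_\mu\dim L_\mu\cdot(\delta\ch_E)(zp^\mu)$. Hence
$\eta_{V\otimes L}=\ch_L\cdot\,\eta_V$.

Let $\mathbb F$ be the fraction field of $\C[P]$. We have shown that
$V\mapsto\eta_V$ extends to an $\mathbb F^W$-linear map $b\mapsto\eta_b$ from
$\mathbb F^{W_K}$ to the alternating part of $\mathbb F\otimes\mathcal D$. Take
dual bases $b_i,b_i^\vee$ of $\mathbb F^{W_K}$ for the form
$\sum_{w\in W}w(bb')$, and put $\eta'=\sum_ib_i^\vee\eta_{b_i}$. Then
$\eta_b=\Alt(b\eta')$, and $\eta'$ is $W_K$-alternating. Weyl's character
formula for $K$ gives
\begin{equation}\label{eq:eta}
\eta_{V_\mu}=\Alt(e^\mu\eta),\qquad
\eta=|W_K|\,\eta'\prod_{\alpha\in\cR_c^+}(1-e^{-\alpha})^{-1}.
\end{equation}
Note that $w\eta=e^{w\rho_c-\rho_c}\eta$ for $w\in W_K$.

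Choose $0\ne b\in\C[P]^W$ with $b\eta\in\mathcal D$, and take $\mu$ far from all
walls. The support of $b\eta_{V_\mu}=\Alt(e^\mu b\eta)$ consists of $|W|$
clusters of bounded size that are far apart. Each lies within bounded distance
of a point of $Wz_{V_\mu}$. So $z_{V_\mu}$ is regular, and $\eta_{V_\mu}$ is a
sum of $|W|$ point masses, one for each cluster. Comparing one cluster shows
that $\eta$ is a multiple of a point mass, say at $\theta p^{\rho_c}$. The point
$\theta$ is fixed by $W_K$. Now \eqref{eq:eta} gives both formulas for all $\mu$.

It remains to compute $\theta^\alpha$. It is $1$ on $\cR_c$, so $\theta$ is
central in $K_\C$. On $\cR_n$ it therefore takes at most two values, which are
inverse to each other, and which lie in $\{\pm1\}$ if $K$ is semisimple. Let
$\alpha$ be a non-compact simple root. For $\mu$ deep in the dominant chamber
the phase of $\delta(z_V)$ tends to that of $\theta^\rho$. In the adjacent
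chamber across $\alpha$ it tends to that of $-\theta^{\rho-\alpha}$. As $d_V>0$,
we get $\theta^\alpha<0$. This settles the case that $K$ is semisimple.

In the Hermitian case, let $\chi^{\pm1}$ be the generating characters, of weights
$\pm\zeta$. Then $\log\theta=a\zeta$ with $a\in\R$. There is a Hopf automorphism
of $\uq$ that preserves $\uqb$ and swaps $\chi^{\pm1}$. If the marked node $i$ of
\cite[\S2]{Mee25} is fixed by $\tau$, we change the signs of $E_i$ and $F_i$.
Otherwise we use $\tau$, corrected by a torus element; this is possible because
$c_{\tau(i)}=\pm c_i$. By Lemma \ref{lem:star} the automorphism multiplies each
$\cK_{L(\lambda)}$ by a scalar. By \eqref{eq:K2} these scalars form a character
of the finite group $P/\mathbb Z\cR$. So $\log z_{\chi}$ and $\log z_{\chi^{-1}}$
have the same length, which gives $|a+1|=|a-1|$ and $a=0$.
\end{proof}

The stabilizer of $\theta$ is $W_K$. The set
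$W^1=\{u\in W:u\cR_c^+\subset\cR^+\}$ represents $W/W_K$. For $u\in W^1$ and a
$K$-type $V$ put $N_V^u=N(uz_V)$.

\begin{lem}\label{lem:char}
The point $uz_V$ is maximal, and
\[[N_V^u]=\sum_{w\in W_K}\sgn(w)[M(uwz_V)],\qquad
N_V^u\otimes E\cong\bigoplus_{V'}(N^u_{V'})^{\oplus[V\otimes E:V']}.\]
\end{lem}
\begin{proof}
We use Jantzen's translation argument. Put $W'=uW_Ku^{-1}$ and
$x=u(\mu+\rho_c)$, and write $M_y=M(u(\theta)p^y)$ for $y\in x+P$. Two modules
$M_y$ have the same central character only if their indices are
$W'$-conjugate. As $x$ is dominant and regular for $W'$, the point $uz_V$ is
maximal and $[N_V^u]=\sum_{w\in W'}n_w[M_{wx}]$ with $n_1=1$.

Let $\alpha$ be a simple root of $u\cR_c^+$. Choose a $W'$-dominant $x'\in x+P$
with stabilizer $\{1,s_\alpha\}$ in $W'$. Tensor with the simple module of
extremal weight $x'-x$, and project to the central character of $M_{x'}$. For
$w\in W'$ we have $|wx'-x|>|x'-x|$ unless $wx'=x'$. So this exact functor sends
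$M_{wx}$ to $M_{wx'}$. By Theorem \ref{thm:JL}(iii) it kills
$M_x/M_{s_\alpha x}$, and hence $N_V^u$. Thus $n_{ws_\alpha}=-n_w$, which proves
the first formula.

The second formula follows in the Grothendieck group, by Weyl's character
formula for $K$. The modules $N^u_{V'}$ have distinct central characters and no
self-extensions in $\mathcal O$, so the sum is direct.
\end{proof}

Put $z'=\theta^{-1}p^{\rho_c}$ and $N'_v=N(vz')$ for $v\in W^1$. Let $N^-_v$ be
the lowest weight module with restricted dual $N'_v$. Its central character is
$z'^{-1}\in Wz_\epsilon$.

\begin{prop}\label{prop:equiv}
The assignment $V\mapsto N_V^u$ extends to a fully faithful functor on $\cM$
that commutes with $-\otimes E$ and takes $\cK$ to $Q$. There is also such a
functor with $\epsilon\mapsto N_v^-$. For each $K$-type $V$ the maps $\iota_V$ are
surjective.
\end{prop}
\begin{proof}
Let $N=N_V^u$. As $M(uz_V)$ is projective, every map $N\to N\otimes E$ lifts to
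the Verma module. By Theorem \ref{thm:JL}(ii) and duality, the natural maps
$\iota_N:\cH(E,F)\to\Hom_\uq(N\otimes E,N\otimes F)$ are surjective.

Take $V=\epsilon$, and let $f\in\cH(\C,E)$ with $\iota_\epsilon(f)=0$. For all
$g\in\cH(E,\C)$ we have $\iota_N(gf)=\iota_\epsilon(gf)=0$, because the central
characters agree. Since $N\otimes E$ is semisimple, $\iota_N(f)=0$. By Lemma
\ref{lem:char} the targets of $\iota_N$ and $\iota_\epsilon$ have the same
dimension. So $\iota_\epsilon$ is surjective and has the same kernel as
$\iota_N$.

This defines the functor $E\mapsto N\otimes E$, which extends to summands. It
takes $\cK$ to $Q$, so it preserves central characters and sends $V$ to
$N_V^u$. The first paragraph now shows that $\iota_V$ is surjective. Lemma
\ref{lem:char} also holds with $\theta^{-1}$ in place of $\theta$, so by duality
the argument applies to $N=N^-_v$.
\end{proof}

\subsection{The construction}
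We regard $\cN^{uv}(V)=N_V^u\otimes N_v'$ as a space of linear maps
$Y:N_v^-\to N_V^u$. Using Proposition \ref{prop:equiv}, we let
$\varphi\otimes\psi\in H(V,V')$ act by
\begin{equation}\label{eq:act}
Y\mapsto\tr_L(\varphi\,Y\psi),\qquad\varphi:N_V^u\to N^u_{V'}\otimes L,\quad
\psi:N_v^-\otimes L\to N_v^-.
\end{equation}
This makes $\cN^{uv}$ a functor from $H$ to $\uq$-modules.

\begin{defi}
Let $z\in T$ be regular with $\log z$ dominant. Let $S^{uv}_z(V)$ be the space of
highest weight vectors in $\cN^{uv}(V)[zp^{-\rho}]$. We denote by $\pi_z^{uv}$
the $G_q$-module with multiplicity spaces $S_z^{uv}(V)^*$.
\end{defi}

Let $\cS(E)$ be the commutant of the diagonal image of $\uq$ in
$\uq\otimes\End(E)\otimes\uq$.

\begin{lem}\label{lem:univ}
For each $K$-type $V$ there is a surjective homomorphism
$\cS(E)\to H(V\otimes E,V\otimes E)$ that is compatible with the actions on all
the modules $N_V^u\otimes E\otimes N_v'$. The element
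$\triangle(\ch_F)\in\cS(\C)$ maps to $C_F$.
\end{lem}
\begin{proof}
Let $\sum a_i\otimes b_i\in\cS(E)$, with linearly independent
$a_i\in\uq\otimes\End(E)$. The commutation relation is equivalent to
\[\sum S(y_{(1)})a_iy_{(2)}\otimes b_i=\sum a_i\otimes y_{(1)}b_iS(y_{(2)}),
\qquad y\in\uq .\]
So the $b_i$ span a finite dimensional module $L$ for the adjoint action. The
element is then the composite of $x\mapsto\sum a_ix\otimes b_i$, which lies in
$\cH(E,E\otimes L)$, with the action of $L$ on the last factor. After
transposing the last factor we get
\begin{equation}\label{eq:S}
\cS(E)=\bigoplus_{L\text{ simple}}\cH(E,E\otimes L)\otimes\cH(L,\C),
\end{equation}
with the action \eqref{eq:act}. The required map is $\iota_V\otimes\iota_\epsilon$.

For the last claim, let $e:\cN\otimes N^-\to N$ be the evaluation map, where
$\cN=N\otimes N'$. Naturality and \eqref{eq:K1} give
\[Q_{N,F}(e\otimes1)(1\otimes Q_{N^-,F}^{-1})
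=(e\otimes1)(1\otimes c_{F,N^-})(Q_{\cN,F}\otimes1)(1\otimes c_{F,N^-}^{-1}).\]
Apply $\tr_F$. By \eqref{eq:slide}, $Y\mapsto\tr_F(Q_{N,F}(Y\otimes1)Q_{N^-,F}^{-1})$
is the action of the central element $\ch_F$ on $\cN$, for all $N$ and $N'$.
\end{proof}

The next proof adapts an argument of Lepowsky and McCollum \cite{LM73}.

\begin{prop}\label{prop:simple}
For fixed $z$, the non-zero modules $\pi_z^{uv}$ are simple and pairwise
non-isomorphic.
\end{prop}
\begin{proof}
If $\pi_z^{uv}\ne0$, then $u(\theta)v(\theta)^{-1}=z/|z|$, so $u$ determines $v$.
We can therefore choose the signs of the $N^u_\epsilon$ so that all highest
weight vectors in question have the weight of one Verma module $M=M(z)$. The
highest weights of the $K$-types of these modules lie in one class modulo
$\mathbb Z\cR$ for each $(u,v)$. Any two $K$-types from one class occur in a
product $E=E_1\otimes E_2$ of two simple modules. So it suffices to prove the
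following statement about
\[\cN=\bigoplus_{(u,v)}N_\epsilon^u\otimes E_1\otimes E_2\otimes N_v'.\]
Let $x,x':M\to\cN$ be $\uq$-linear, and suppose that $x'$ has zero component
wherever $x$ has. Then $x'=ax$ for some $a\in\uq^{\otimes4}$ that commutes with
the diagonal copy of $\uq$. By Lemma \ref{lem:univ} such an $a$ acts through $H$.

Let $\mathcal F\subset\uq^{\otimes4}$ be the locally finite part for the diagonal
adjoint action. It contains the iterated coproducts, placed in the first $k\le4$
factors, of the locally finite elements $K_{-2\lambda}$, $E_iK_{-2\lambda}$ and
$F_iK_iK_{-2\lambda}$, with $\lambda$ dominant and regular. So an
$\mathcal F$-submodule of $\cN$ is graded by the four weights separately, and is
then stable under $\uq^{\otimes4}$. The summands of $\cN$ are simple over
$\uq^{\otimes4}$ and have disjoint weights. Hence there is a finite dimensional
adjoint submodule $L\subset\mathcal F$ such that the image of the $\uq$-linear map
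\[L\otimes M\to\cN,\qquad b\otimes m\mapsto b\,x(m),\]
contains the image of $x'$. As $M$ is projective, $x'$ lifts to a map
$M\to L\otimes M$. By Theorem \ref{thm:JL}(ii), combined with the braiding, the
lift is $m\mapsto\sum b_i\otimes y_im$ for an intertwining element
$\sum b_i\otimes y_i\in L\otimes\uq$. Then $a=\sum b_iy_i$, with $y_i$ embedded
diagonally, has the required properties.
\end{proof}

\subsection{The $K$-types}
For a $\uq$-endomorphism $a$ of a tensor product $\cN$ of two highest weight
modules, put
\[\Theta_z(a;\cN)=\sum_{w\in W}\sgn(w)\Tr\big(a\,|\,\cN[zp^{-w\rho}]\big).\]
For $a=1$ this is the coefficient of $\ch M(z)$ in $\ch\cN$. Decomposing $\cN$
into generalized eigenspaces of $a$ and of the center gives
\begin{align}
\Theta_z(af;\cN)&=f(z)\,\Theta_z(a;\cN)&&\text{for }f\in\C[P]^W,\label{eq:T1}\\
\Theta_z(a;\cN^{uv}(V))&=\Tr\big(a\,|\,S_z^{uv}(V)\big)
&&\text{for regular $z$ with $\log z$ dominant.}\label{eq:T2}
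\end{align}
The second identity holds because such $z$ is maximal.

\begin{defi}[Discrete parameters]\label{def:par}
Let $s=\theta\,w(\theta)^{-1}$ with $w\in W$. Let $G_\R^s$ be the connected
centralizer of $s$ in $G_\R$, and put $K^s=K\cap G_\R^s$. Let $\rho_s$ be a Weyl
vector of the root system $\cR_s=\{\alpha:s^\alpha=1\}$. A \emph{discrete
parameter} is a pair $(s,\Lambda)$ with $\Lambda\in\rho_s+P$ and
$(\Lambda,\alpha)\ne0$ for all $\alpha\in\cR_s$. We write
$\pi^{\mathrm{cl}}_{s,\Lambda}$ for the discrete series representation of
$G_\R^s$ with Harish-Chandra parameter $\Lambda$.
\end{defi}

\begin{prop}\label{prop:blattner}
The module $\pi_z^{uv}$ is non-zero exactly when $u^{-1}z=sp^\Lambda$ for a
discrete parameter with $s=\theta\,u^{-1}v(\theta)^{-1}$. In that case
\[\dim S_z^{uv}(V)=\dim\Hom_{K^s}(V,\pi^{\mathrm{cl}}_{s,\Lambda}).\]
Each $W_K$-orbit of discrete parameters with $sp^\Lambda\in Wz$ arises from
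exactly one pair $(u,v)$.
\end{prop}
\begin{proof}
Use the positive system $u^{-1}\cR^+\supset\cR_c^+$, for which
$\Lambda=u^{-1}\log z$ is dominant. For $\Psi\subset\cR$ let $\delta_\Psi$ be the
product of the $e^{\alpha/2}-e^{-\alpha/2}$ over the positive roots in $\Psi$.
Put $\cR_c'=u^{-1}v\cR_c$ and $\cR_n'=u^{-1}v\cR_n$. The compact roots of
$G_\R^s$ are $\cR_c\cap\cR_c'$, and the non-compact ones are $\cR_n\cap\cR_n'$. By
Lemma \ref{lem:char} and \eqref{eq:T2}, the dimension is the coefficient of
$e^\Lambda$ in
\[\frac{\ch V\cdot\delta_{\cR_c}}{\delta_{\cR_n'}}
=\frac{\ch V\cdot\delta_{\cR_c\cap\cR_c'}}{\delta_{\cR_n\cap\cR_n'}},\]
expanded in negative powers. This coefficient vanishes unless
$\Lambda\in\rho_s+P$. Regularity of $z$ means that $\Lambda$ is regular for
$\cR_s$.

Decompose $\ch V$ into irreducible characters of $K^s$. For each of them the
coefficient is Blattner's expression, which equals its multiplicity in
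$\pi^{\mathrm{cl}}_{s,\Lambda}$ by the theorem of Hecht and Schmid \cite{HS75}.
Every $K^s$-type occurs in some $V$, so $\pi_z^{uv}\ne0$.

Conversely, let $(s,\Lambda)$ be given with $sp^\Lambda\in Wz$. There is a unique
$w$ with $w(sp^\Lambda)=z$. The pair $(u,v)$ is determined by $u\theta=w\theta$
and $v\theta=w(\theta s^{-1})$.
\end{proof}

For each regular $W$-orbit we fix one representative $z$ with $\log z$ dominant.
We write $\pi_{s,\Lambda}$ for the module $\pi_z^{uv}$ that corresponds to the
orbit of $(s,\Lambda)$.

\section{Identification with the discrete series}\label{sec:iden}
We first express the Haar integral through the modules $\cN^{uv}$.

\begin{thm}\label{thm:traceformula}
Let $V$ be a $K$-type and $a\in H_V$. For all $\xi\in P$ that lie sufficiently
deep in the dominant chamber,
\[d_V\,h(am_\xi)=\sum_{u,v\in W^1}\frac{\delta(p^\rho)}{\delta(uz_\epsilon)\delta(vz')}
\sum_{z}\delta(z)\,\Theta_z(a;\cN^{uv}(V))\,z^\xi .\]
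Here $z$ runs over the points $u(z_V)v(z')p^{-\rho-\beta}$, with $\beta$ a sum
of positive roots, and the coefficients grow at most exponentially in $\beta$.
\end{thm}
\begin{proof}
Lift $a$ to $\cS(\C)$ by Lemma \ref{lem:univ}. For $b\in\cS(\C)$, the component
$L=\C$ in \eqref{eq:S} lies in $\C[P]^W\otimes\C[P]^W$. Let $h_{z_1,z_2}(b)$ be
its value on $M(z_1)\otimes M(z_2)$. Then $h=h_{z_V,z'}$. We claim that for all
$z_1,z_2\in T$,
\begin{multline}\label{eq:univ}
\delta(z_1)\delta(z_2)\,h_{z_1,z_2}(am_\xi)\\
=\delta(p^\rho)\sum_{w,w'\in W}\sgn(ww')\sum_z\delta(z)\,
\Theta_z\big(a;M(wz_1)\otimes M(w'z_2)\big)z^\xi .
\end{multline}

First let $z_i=p^{\lambda_i+\rho}$ with $\lambda_i\in P$ dominant, and put
$\cN=L(\lambda_1)\otimes L(\lambda_2)$. As $\cC$ is spherical, the quantum trace
of $b\in\cS(\C)$ on $\cN$ can be computed by closing the first factor to the left
and the second to the right. For the summand $L$ of \eqref{eq:S} the result
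factors through $\Hom_\uq(\C,L)$. Hence
\[\tr_\cN(b)=\delta(p^\rho)^{-2}\,\delta(z_1)\delta(z_2)\,h_{z_1,z_2}(b).\]
On the other hand, $\Theta_z(a;\cN)$ is alternating in $z$, and at
$z=p^{\lambda+\rho}$ it is the trace of $a$ on the multiplicity space of
$L(\lambda)$. Therefore
\[\tr_\cN(am_\xi)=\delta(p^\rho)^{-1}\sum_z\delta(z)\,\Theta_z(a;\cN)z^\xi .\]
Since $a\in\uq\otimes\uq$, the number $\Theta_z(a;-\otimes-)$ is additive on exact
sequences in each variable. So Weyl's character formula gives \eqref{eq:univ} at
these points.

Next, consider the trace of $a$ on the weight space of depth $\beta$ in
$M(z_1)\otimes M(z_2)$. It is a Laurent polynomial in the two highest weights,
and its degree is bounded independently of $\beta$. Let $k$ be the height of
$\beta$. If both $\lambda_i-k\rho$ are dominant, this weight space is also a
weight space of $L(\lambda_1)\otimes L(\lambda_2)$. There the trace is bounded by
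$C^{1+|\lambda_1|+|\lambda_2|}$, by the operator norm of $a$. Interpolate with
the $\lambda_i-k\rho$ in a fixed finite grid. This shows that the coefficients
of the polynomial grow at most exponentially in $k$.

So, for $\xi$ sufficiently deep, the right side of \eqref{eq:univ} converges to
a Laurent polynomial in the highest weights. The left side is one too. As the
dominant integral weights are Zariski dense, \eqref{eq:univ} holds everywhere.

Finally take $(z_1,z_2)=(z_V,z')$. Group the terms by cosets of $W_K$, using
Lemma \ref{lem:char}, and substitute $\delta(z_V)=d_V\delta(z_\epsilon)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\rank K=\rank G$. The modules $\pi_{s,\Lambda}$ are unitary, and
$(s,\Lambda)\mapsto\pi_{s,\Lambda}$ is a bijection from the $W_K$-orbits of
discrete parameters onto the discrete series of $G_q$. The representation
$\pi_{s,\Lambda}$ has infinitesimal character $sq^{-2\Lambda}$, multiplicities
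\[[\pi_{s,\Lambda}:V]=\dim\Hom_{K^s}(V,\pi^{\mathrm{cl}}_{s,\Lambda}),\]
and formal degree
\[d(\pi_{s,\Lambda})=\frac{\delta(q^{-2\rho})}{|\delta(\theta q^{-2\rho_c})|^2}
\prod_{\alpha\in\cR^+}\big|q^{-(\Lambda,\alpha)}-s^\alpha q^{(\Lambda,\alpha)}\big|.\]
\end{thm}
\begin{proof}
Fix a $K$-type $V$, an element $a\in H_V$, and $z_0\in T$ with $\log z_0$
dominant. Choose $f$ and $\xi_1$ as in Proposition \ref{prop:wiener}. Only
finitely many of the points $z$ in Theorem \ref{thm:traceformula} satisfy
$(\log z-\log z_0,\xi_1)>-1$. After multiplying $f$ by an invariant polynomial,
we may assume that it vanishes at those that are not in $Wz_0$.

Insert Theorem \ref{thm:traceformula}, applied to $af$, in Proposition
\ref{prop:wiener}, and use \eqref{eq:T1}. There is $\varepsilon>0$ such that
every remaining $z\notin Wz_0$ satisfies
\[|z/z_0|^\xi\le p^{-\varepsilon n(1+|\beta|)+O(\sqrt n)},\qquad\xi\in\Xi_n,\]
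uniformly in $\beta$. By the exponential bound, the total contribution of these
points tends to zero. For $z\in Wz_0$ we have $|z/z_0|^\xi\le1$ on the dominant
chamber, so the average of $(z/z_0)^\xi$ tends to zero unless $z=z_0$. We obtain
\[|W_{z_0}|\,d_V\,\nu_a(\{z_0\})=\sum_{u,v\in W^1}
\frac{\delta(p^\rho)\,\delta(z_0)}{\delta(uz_\epsilon)\,\delta(vz')}\,
\Theta_{z_0}(a;\cN^{uv}(V)).\]

If $z_0$ is singular, the right side is zero. If $z_0$ is regular, then
$W_{z_0}=1$, and by \eqref{eq:T2} we have a formula of the form \eqref{eq:fd}, in
which $\Pi_{z_0}$ is the set of non-zero $\pi_{z_0}^{uv}$. By Propositions
\ref{prop:simple} and \ref{prop:blattner} these modules are simple, pairwise
non-isomorphic and labeled as stated. Modules for different orbits $Wz_0$ are
distinguished by the center. So Lemma \ref{lem:red} applies.

It remains to simplify the coefficient. We have
$\delta(t)=t^\rho\prod_{\alpha>0}(1-t^{-\alpha})$, and the factors of the product
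are positive for $t=z_0$, $uz_\epsilon$ and $vz'$. The phases of the three terms
$t^\rho$ cancel, because $z_0/|z_0|=u(\theta)v(\theta)^{-1}$. So the coefficient
equals $\delta(p^\rho)|\delta(z_0)|/|\delta(z_\epsilon)|^2$, which is the stated
formal degree.
\end{proof}

\section{Some applications}\label{sec:apl}
\subsection{The Haar integral on spherical functions}
\begin{cor}\label{cor:haar}
Let $\rank K=\rank G$ and $V=V_\mu$. The spectral measure $\nu$ of the center on
$H_V$ is determined by its moments
\[\int\ch_\lambda d\nu=
\frac{\ch_\lambda(\theta q^{-2(\mu+\rho_c)})\,\ch_\lambda(\theta^{-1}q^{-2\rho_c})}
{\dim_qL(\lambda)}.\]
The atomic part of the Haar integral on $H_V$ is
\[a\mapsto d_V^{-1}\sum_{(s,\Lambda)\bmod W_K}d(\pi_{s,\Lambda})
\Tr\big(a\,|\,(\pi_{s,\Lambda})_V\big).\]
\end{cor}
\begin{proof}
The central element $\tr_EQ_{-,E}^{-1}$ is $z\mapsto\ch_E(z^{-1})$. So the first
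formula follows from \eqref{eq:haar} and Proposition \ref{prop:zV}. The $C_E$ are
self-adjoint, hence these moments determine $\nu$. The second formula is
\eqref{eq:fd}.
\end{proof}

Let $G_\R$ be Hermitian and let $V=\chi$ be a character. Then $H_\chi$ is the
algebra of zonal spherical functions for $\uqb$ and its shift of base point
$\Psi_\chi(\uqb)$. See \cite{Mee25,Sch26} for the relation of such functions with
Macdonald--Koornwinder polynomials. By Corollary \ref{cor:haar}, the mass points
of their orthogonality measure come from the discrete series of the groups
$G_\R^s$ that contain $\chi|_{K^s}$.

\subsection{Examples}
\begin{ex}
Let $G_\R=SL(2,\R)$. Then $s=\pm1$, and each sign gives a copy of the classical
discrete series. On $H_{\chi^l}$ with $l>0$, the atoms lie at $\pm q^{-n}$ for
$n=l-1,l-3,\ldots>0$, and have masses
\[\frac{(q^{-1}-q)(q^{-n}-q^n)}{2(q^{-l}+q^l)}.\]
By \cite{Koo93} the Haar integral is the Askey--Wilson measure in base $q^2$ with
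parameters $\pm q^{1-l},\pm q^{1+l}$. For $l=2$, the Askey--Wilson mass formula
and ours both give $(1-q^2)^2/(2+2q^4)$.
\end{ex}

\begin{ex}
Let $G_\R=SU(m,n)$ with $m\le n$. Up to $W_K$, the element $s$ is diagonal with
$k$ entries $-1$ in each of the two blocks, where $0\le k\le m$. So the discrete
series of $G_q$ consists of $m+1$ families. The $k$-th family is parametrized by
the discrete series of $S(U(k,k)\times U(m-k,n-k))$.
\end{ex}

\end{document}
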